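\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\renewcommand{\labelenumi}{(\theenumi)}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\ran}{\operatorname{ran}}

\title{{\Large\bf Finding is as easy as detecting: optimal search\\ by Szegedy walks on graphs and crystal lattices}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent{\bf Abstract}.
We prove that a quantum walk can find a marked vertex in the time needed to detect one, up to an absolute constant factor.
First, we deform the marked subspace of a twisted Szegedy walk along a path whose projections are given by M\"obius functions of the walk operators, and we drag the state along this path.
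Secondly, using a twisted walk on the time axis, we convert an arbitrary $T$-step detection algorithm into an $O(T)$-step finding algorithm.
For every reversible Markov chain and every marked set, a marked vertex is found in $O(\sqrt{\HT})$ steps, where $\HT$ is the hitting time. No logarithmic factor is lost.
More precisely, the best success probability after $T$ steps of the Szegedy walk is comparable to the probability that the stationary chain meets the marked set within $T^2$ steps.
Finally, on crystal lattices this law holds for all local quantum algorithms, so that search by the Grover walk is optimal for every shape of the marked set.
\end{small}

\section{Introduction}

The Szegedy walk attaches a unitary operator to a reversible Markov chain, and lifts the spectrum of the chain to the unit circle \cite{Sze}.
Higuchi, Konno, Sato and Segawa \cite{HKSS} extended this spectral map to twisted Szegedy walks and used it to describe the Grover walk on crystal lattices.
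The original purpose of the Szegedy walk, which they recall at the start of their paper, is search.
Let $M$ be a set of marked vertices, and let $\HT$ be the mean time that the stationary chain needs to reach $M$.
Szegedy showed that $O(\sqrt{\HT})$ quantum steps decide whether $M$ is empty.
His algorithm need not produce an element of $M$. Whether one can be \emph{found} in the same time has been a basic question of the subject since then.

For a single marked vertex the answer is yes.
This was shown for the two-dimensional square lattice by Tulsi \cite{Tul}, following \cite{AKR}, for state-transitive chains in \cite{MNRS}, and for all reversible chains by Krovi, Magniez, Ozols and Roland \cite{KMOR}.
For several marked vertices the bound of \cite{KMOR} involves an extended hitting time, which can be much larger than $\HT$.
Ambainis, Gily\'en, Jeffery and Kokainis \cite{AGJK} reached $\sqrt{\HT}$ up to logarithmic factors for every $M$; see also \cite{HK} for the square lattice and \cite{ACNR} for continuous time.
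The same gap appears for a general initial distribution.
Belovs \cite{Bel} detects a marked vertex in $O(\sqrt{WR})$ steps, where $W$ is the total conductance and $R$ is the effective resistance.
The finding algorithms of Piddock \cite{Pid} and of Apers, Gily\'en and Jeffery \cite{AGJ} lose logarithmic factors; the bound in \cite{Pid} is $O(\sqrt{WR}\log^3|M|)$.
To our knowledge, the loss has not been removed in either setting.

In this paper we show that there is no gap between detecting and finding, and that the reason has nothing to do with Markov chains.
Suppose that marking changes the final state of an \emph{arbitrary} $T$-step algorithm by a vector of norm $\delta$.
Then $O(T)$ steps of the same kind, applied to one copy of the same initial state, find a marked element with probability at least $\delta^2/10$ (Theorem~\ref{reduction}).
For comparison, measuring at a random step gives order $\delta^2/T^2$ \cite{BBBV}, and testing for a mark at every step gives order $\delta^2/T$ \cite{AHU}.
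A bound independent of $T$ was known when there is exactly one marked element \cite{BHHHP}.

For Szegedy walks we obtain the bound $O(\sqrt{\HT})$ for every reversible chain and every marked set (Theorem~\ref{hitting}), and the bound $O(\sqrt{WR})$ for every initial distribution (Theorem~\ref{resistance}).
We also determine the best success probability at every time (Theorem~\ref{law}):
\[
\text{best success probability after $T$ walk steps}\ \asymp\ \mathbb P_\pi(\tau_M<T^2).
\]
Here $\tau_M$ is the first time at which the stationary chain is in $M$, and the constants are absolute.
An optimality result of this type for one marked vertex is in \cite{MNRS}.

On a lattice one may compete with all local algorithms, in the sense of Aaronson and Ambainis \cite{AA}.
Li \cite{Li} recently answered their question by proving, with an electrostatic argument, that one marked vertex among the $N$ vertices of the two-dimensional square lattice requires $\Omega(\sqrt{N\log N})$ local steps.
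We show that on every crystal lattice, and for an unknown translate of any marked set, the displayed law holds among all local algorithms and is attained with the Grover walk (Theorem~\ref{crystal}).

The algorithms of \cite{KMOR,AGJK,Pid} weaken the absorption at marked vertices by a parameter, which in general has to be tried on many scales.
We keep the absorption fixed and rescale time instead.
A M\"obius transformation of the unit circle turns the walk into a walk that is $\lambda$ times faster and has its own marked subspace.
Projecting onto that subspace costs about $\lambda$ steps.
The subspace moves at bounded speed in $\log\lambda$, whatever the graph and the marked set are, and at $\lambda=1$ it consists of marked states.
Dragging the state from a large $\lambda$ down to $1$ therefore costs a geometric sum (Theorem~\ref{transport}).

This path of subspaces is the new ingredient. The other tools are borrowed.
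Dragging by measurements is the quantum Zeno method \cite{CDFGGL,AT}, used with a non-uniform schedule as in \cite{LT}.
Polynomials of a unitary are implemented as in \cite{MW}.
The walk on the time axis is a form of the Feynman--Kitaev clock \cite{KSV}.
Our upper bounds on success probabilities use the hybrid argument of \cite{BBBV} with a cut-off, and on lattices they are close in spirit to \cite{Li}.

Section~2 introduces twisted Szegedy walks with marked vertices and constructs the path.
Section~3 contains the reduction from finding to detecting.
Section~4 treats hitting times and effective resistances, and Sect.~5 treats local algorithms and crystal lattices.
All implied constants are absolute unless stated otherwise.

\section{Twisted Szegedy walks with marked vertices}

\subsection{Definition of the walks}

We follow the notation of \cite{HKSS}, but allow the twist to take matrix values.
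Let $G=(V,D)$ be a finite graph with vertex set $V$ and arc set $D$.
An arc $e$ has an origin $o(e)$, a terminus $t(e)$ and an inverse $\bar e$.
Multiple edges and loops are allowed, and so are \emph{half-loops}, that is, arcs with $e=\bar e$.
Fix a finite-dimensional Hilbert space $\cX$ and put $\cH=\ell^2(D;\cX)$.

A \emph{weight} is a function $w:D\to\mathbb C$ with $\sum_{o(e)=v}|w(e)|^2=1$ for every $v$.
A \emph{twist} assigns to each arc a unitary $\Theta(e)$ on $\cX$, with $\Theta(\bar e)=\Theta(e)^{-1}$.
A \emph{marking} assigns to each vertex an orthogonal projection $\Pi_v$ on $\cX$.
For $f\in\ell^2(V;\cX)$ and $\psi\in\cH$ set
\begin{gather*}
(d_A^*f)(e)=w(e)f(o(e)),\qquad (S\psi)(e)=\Theta(e)\psi(\bar e),\\
(\Pi\psi)(e)=\Pi_{o(e)}\psi(e).
\end{gather*}
Then $d_A^*$ is an isometry, $S$ is a self-adjoint unitary, and $\Pi$ is an orthogonal projection which preserves $\cA=\ran d_A^*$.
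Put $\cA_0=\cA\cap\ker\Pi$.

\begin{definition}
Let $C$ and $C_M$ be the self-adjoint unitaries whose $(+1)$-eigenspaces are $\cA$ and $\cA_0$, respectively.
The twisted Szegedy walk is $U=SC$, and the marked walk is $U_M=SC_M$.
A unit vector $\psi$ is \emph{stationary} if $S\psi=C\psi=\psi$.
\end{definition}

For $\cX=\mathbb C$ and $\Theta(e)=e^{-i\theta(e)}$, the operator $U$ is the walk of \cite{HKSS}.
In this scalar case a marking is the indicator function of a set $M\subset V$.

\begin{definition}
A \emph{walk algorithm} acts on $\cH$ and on ancilla qubits.
A \emph{step} is one application of $S$, $C$ or $I-2\Pi$, possibly controlled by the ancillas.
Between steps, the algorithm may apply unitaries and measurements to the ancillas alone.
It \emph{succeeds} if a final measurement of $\{\Pi,I-\Pi\}$ gives $\Pi$.
\end{definition}

In the scalar case, success means that the walker is found at a vertex of $M$.
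The operator $C_M$ equals $C$ on $\ker\Pi$ and $-I$ on $\ran\Pi$, and $C$ commutes with $\Pi$.
So $C_M$ costs three steps: record the mark in an ancilla, act accordingly, and erase the record.

\begin{definition}
For a stationary state $\psi$ and $\lambda\ge1$, the \emph{capacity} of the marking at scale $\lambda$ is
\[
\capa_\lambda(\psi)=\min\Big\{\|h\|^2+\frac{\lambda^2-1}{4}\,\|h-Sh\|^2:\ h\in\cA,\ \Pi h=\Pi\psi\Big\}.
\]
\end{definition}

\subsection{Spectral map of the deformed walk}

For $\lambda\ge1$ put $r=(\lambda-1)/(\lambda+1)$ and
\[
B_\lambda=\frac{I+S}{2}+\lambda\,\frac{I-S}{2}=\frac{\lambda+1}{2}(I-rS),\qquad
b_\lambda(z)=\frac{z-r}{1-rz}.
\]
The function $b_\lambda$ maps the unit circle to itself and fixes $1$.
Let $Q_\lambda$ and $Q^0_\lambda$ be the orthogonal projections onto $B_\lambda\cA$ and $B_\lambda\cA_0$.
Since these spaces are nested,
\[
K_\lambda=Q_\lambda-Q^0_\lambda
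\]
is an orthogonal projection. As $B_1=I$, we have $\ran K_1=\cA\cap\ran\Pi$.

\begin{proposition}\label{key}
Let $\lambda,\mu\ge1$.
\begin{enumerate}
\item $2Q_\lambda-I=S\,b_\lambda(U)$ and $2Q^0_\lambda-I=S\,b_\lambda(U_M)$. Hence
\begin{equation}\label{K}
K_\lambda=\tfrac12\,S\big(b_\lambda(U)-b_\lambda(U_M)\big).
\end{equation}
\item If $x\in\ran K_\lambda$, then $\|K_\mu x\|^2\ge\big(1-\frac12\log^2(\lambda/\mu)\big)\|x\|^2$.
\item If $\psi$ is stationary, then $\|K_\lambda\psi\|^2=\capa_\lambda(\psi)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If $a\in\cA$, then $Ua=Sa$, so $(I-rU)a=(I-rS)a$ lies in $B_\lambda\cA$. Therefore
\[
S(2Q_\lambda-I)(I-rU)a=(S-r)a=(U-r)a .
\]
If $a\perp\cA$, then $Ua=-Sa$, so $(I-rU)a=(I+rS)a$.
This vector is orthogonal to $B_\lambda\cA$, because $(I-rS)(I+rS)=(1-r^2)I$. Therefore
\[
S(2Q_\lambda-I)(I-rU)a=-(S+r)a=(U-r)a .
\]
Since $I-rU$ is invertible, $S(2Q_\lambda-I)=b_\lambda(U)$.
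The same argument applies to $\cA_0$ and $U_M$.

(2) Put $q=\mu/\lambda$ and $\gamma=|\log q|$.
The self-adjoint operator $B_\mu B_\lambda^{-1}$ has spectrum in $\{1,q\}$, so
\[
\Big\|I-\frac{2}{1+q}B_\mu B_\lambda^{-1}\Big\|\le\frac{|1-q|}{1+q}=\tanh\frac\gamma2\le\frac\gamma2 .
\]
It maps $B_\lambda\cA$ onto $B_\mu\cA$, which gives $\|(I-Q_\mu)Q_\lambda\|\le\gamma/2$.
Using $\cA_0$ and exchanging $\lambda$ and $\mu$, we also get
\[
\|Q^0_\mu(I-Q^0_\lambda)\|=\|(I-Q^0_\lambda)Q^0_\mu\|\le\gamma/2 .
\]
Now $x=Q_\lambda x=(I-Q^0_\lambda)x$. Thus
\[
\|x\|^2-\|K_\mu x\|^2=\|(I-Q_\mu)x\|^2+\|Q^0_\mu x\|^2\le\frac{\gamma^2}{2}\|x\|^2 .
\]

(3) We have $\psi=B_\lambda\psi\in B_\lambda\cA$.
So $\|K_\lambda\psi\|$ is the distance from $\psi$ to $B_\lambda\cA_0$, which is the minimum of $\|B_\lambda h\|$ over $h\in\psi+\cA_0$.
Finally, $\|B_\lambda h\|^2=\|h\|^2+\frac14(\lambda^2-1)\|h-Sh\|^2$.
\end{proof}

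\begin{remark}\rm
Under the spectral map of \cite{Sze,HKSS}, an eigenvalue $\cos\phi$ of the discriminant gives the eigenvalues $e^{\pm i\phi}$ of $U$.
The map $b_\lambda$ sends them to $e^{\pm i\phi'}$ with $\tan(\phi'/2)=\lambda\tan(\phi/2)$.
Part (1) says that this accelerated evolution is again the product of $S$ and a coin, and that marking changes the new coin exactly by a sign on $\ran K_\lambda$.
\end{remark}

We say that a circuit \emph{implements} a contraction $X$ on $\cH$ if, with its ancillas started in $0$, the component of its output with all ancillas equal to $0$ is $X$ applied to the input.
The next lemma is due to Motlagh and Wiebe \cite{MW}. We include its short proof.

\begin{lemma}\label{poly}
Let $p$ be a polynomial of degree at most $k$ with $|p|\le1$ on the unit circle, and let $Y$ be a unitary.
Then $p(Y)$ is implemented with one ancilla qubit, $k$ controlled applications of $Y$, and gates on the ancilla that depend only on $p$.
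\end{lemma}

\begin{proof}
By the Fej\'er--Riesz theorem there is a polynomial $q$ of degree at most $k$ such that the vector $v(z)=(p(z),q(z))=\sum_j v_jz^j$ has norm one on the circle.
If $k\ge1$, the coefficient of $z^k$ in $\|v(z)\|^2$ shows that $v_0\perp v_k$.
Choose a $2\times2$ unitary $E$ such that $Ev_0$ has first coordinate zero and $Ev_k$ has second coordinate zero.
Then $\mathrm{diag}(z^{-1},1)Ev(z)$ is a polynomial vector of degree at most $k-1$ and norm one.
By induction, $v(z)$ is obtained from $(1,0)$ by constant unitaries and $k$ factors $\mathrm{diag}(z,1)$.
Replace $z$ by $Y$.
\end{proof}

\begin{lemma}\label{approx}
Let $\lambda\ge1$, let $k\ge1$ be an integer, and put $\eta=e^{-2k/\lambda}$.
With $O(k)$ steps and $O(1)$ ancillas one can implement a contraction $\widetilde K$ such that
\[
\|\widetilde K-K_\lambda\|\le4\eta,\qquad
\|(\widetilde K-K_\lambda)\psi\|\le3\eta\,\|K_\lambda\psi\|\quad\text{for stationary }\psi .
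\]
The circuit depends only on $\lambda$ and $k$.
\end{lemma}

\begin{proof}
Put $\eta_0=r^k$. Since $r\le e^{-2/\lambda}$, we have $\eta_0\le\eta$. Let
\[
g(z)=\frac{1-b_\lambda(z)}2=\frac{(1+r)(1-z)}{2(1-rz)},\qquad
p(z)=\frac{1-2g(z)(1-r^kz^k)}{1+2\eta_0}.
\]
Then $p$ is a polynomial of degree at most $k$.
On the circle $|g|\le1$, so the numerator of $p$ differs from $b_\lambda$ by at most $2\eta_0$.
Hence $|p|\le1$ and $|p-b_\lambda|\le4\eta_0$ there.

Set $\widetilde K=\frac12S\,(p(U)-p(U_M))$.
To implement it, put a control qubit in the uniform superposition and use it to choose between the circuits of Lemma~\ref{poly} for $p(U)$ and $-p(U_M)$.
Then apply a Hadamard gate to the control qubit and $S$ to the walker.
The first estimate follows from \eqref{K}.

If $\psi$ is stationary, then $U\psi=\psi$ and $g(1)=0$, so
\[
K_\lambda\psi=S\,g(U_M)\psi,\qquad
\widetilde K\psi=S\,\frac{I-\eta_0U_M^k}{1+2\eta_0}\,g(U_M)\psi .
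\]
The fraction differs from $I$ by at most $3\eta_0$ in norm, which gives the second estimate.
\end{proof}

\subsection{Finding probability}

\begin{theorem}\label{transport}
Let $\lambda\ge1$ and $0<\varepsilon\le1/2$.
There is a walk algorithm with $O(\lambda\,\varepsilon^{-1}\log\varepsilon^{-1})$ steps and $O(1)$ ancillas, depending only on $\lambda$ and $\varepsilon$, with the following property.
For every twisted Szegedy walk, every marking and every stationary state $\psi$, its success probability on one copy of $\psi$ is at least
\[
(1-\varepsilon)\,\capa_\lambda(\psi).
\]
\end{theorem}

\begin{proof}
Put $m=\lceil12/\varepsilon\rceil+1$ and $J=\lceil m\sqrt\lambda\,\rceil$. For $m\le j\le J$ let
\[
\lambda_j=\max\{1,\ \lambda m^2/j^2\},\qquad k_j=\lceil\lambda_j\log j\rceil .
\]
Thus $\lambda_m=\lambda$ and $\lambda_J=1$.
Let $\widetilde K_j$ be the contraction of Lemma~\ref{approx} for $(\lambda_j,k_j)$. Its error parameter is at most $j^{-2}$.
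The algorithm runs the circuits for $\widetilde K_m,\dots,\widetilde K_J$ in this order, measuring and resetting the ancillas after each of them.
Since $\lambda_j\le4\lambda m^2/j^2$, the number of steps is
\[
O\Big(\lambda m^2\sum_{j\ge m}\frac{\log j}{j^2}\Big)=O(\lambda m\log m).
\]

The branch in which every ancilla measurement gives $0$ is the vector
$\widetilde y=\widetilde K_J\cdots\widetilde K_m\psi$.
So the success probability is at least $\|\Pi\widetilde y\|^2$.
Put
\[
x=K_\lambda\psi,\qquad y=K_{\lambda_J}\cdots K_{\lambda_{m+1}}x .
\]
Then $y\in\ran K_1\subset\ran\Pi$.
We have $0\le\log(\lambda_j/\lambda_{j+1})\le2/j$ and $\sum_{j\ge m}j^{-2}\le1/(m-1)$.
Hence Proposition~\ref{key}(2) gives
\[
\|y\|^2\ge\prod_{j=m}^{J-1}\Big(1-\frac2{j^2}\Big)\|x\|^2\ge\Big(1-\frac2{m-1}\Big)\|x\|^2 .
\]
Next apply the second estimate of Lemma~\ref{approx} to $\widetilde K_m\psi-x$, and the first estimate to the remaining factors.
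All factors are contractions, so
\[
\|\widetilde y-y\|\le\sum_{j\ge m}\frac4{j^2}\,\|x\|\le\frac4{m-1}\|x\| .
\]
Therefore $\|\Pi\widetilde y\|\ge(1-\frac6{m-1})\|x\|\ge(1-\frac\varepsilon2)\|x\|$.
By Proposition~\ref{key}(3), $\|x\|^2=\capa_\lambda(\psi)$.
\end{proof}

The capacity is also an upper bound. We use the hybrid argument \cite{BBBV} in the following form.

\begin{lemma}\label{hybrid}
Let $\Pi$ be an orthogonal projection on a Hilbert space.
Let $Y_n$ and $O_n$ $(1\le n\le T)$ be unitaries, where each $O_n$ is the identity on $\ker\Pi$, and let $\phi_n=Y_nO_n\phi_{n-1}$.
For any $\chi_0,\dots,\chi_T\in\ker\Pi$,
\[
\|\Pi\phi_T\|\le\|\phi_T-\chi_T\|\le\|\phi_0-\chi_0\|+\sum_{n=1}^T\|\chi_n-Y_n\chi_{n-1}\| .
\]
\end{lemma}

\begin{proof}
The first inequality holds because $\Pi\chi_T=0$. For the second, use
$\phi_n-\chi_n=Y_nO_n(\phi_{n-1}-\chi_{n-1})+(Y_n\chi_{n-1}-\chi_n)$.
\end{proof}

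\begin{proposition}\label{converse}
A walk algorithm with $T$ steps, started in a stationary state $\psi$, succeeds with probability at most $2\,\capa_{2T+1}(\psi)$.
\end{proposition}

\begin{proof}
Defer all measurements by adding ancillas.
Let $\xi_n$ be the state of the ancillas just before step $n+1$, or at the end if $n=T$, in the run from which all steps are omitted.
Take $h\in\cA$ with $\Pi h=\Pi\psi$.
Apply Lemma~\ref{hybrid} with $\chi_n=(\psi-h)\otimes\xi_n$, placing the steps $I-2\Pi$ in the $O_n$ and all other operations in the $Y_n$.
The vector $\psi-h$ is fixed by $C$, and $S$ changes it by a vector of norm $\|h-Sh\|$.
So the success probability is at most
\[
\big(\|h\|+T\|h-Sh\|\big)^2\le2\big(\|h\|^2+T(T+1)\|h-Sh\|^2\big).
\]
Since $((2T+1)^2-1)/4=T(T+1)$, minimizing over $h$ proves the claim.
\end{proof}

\section{From detection to finding}

\subsection{Setting}

We now consider an arbitrary algorithm on a finite-dimensional Hilbert space $\cX$, which includes all of its work space.
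Let $\Pi$ be the orthogonal projection onto the marked states.
The algorithm consists of unitaries $Y_1,\dots,Y_T$, which do not depend on the marking, and of oracle calls $O_1,\dots,O_T$.
Each $O_n$ is a unitary that is the identity on $\ker\Pi$.
This covers phase oracles, bit-flip oracles, special coins at marked vertices, and their controlled versions.
For a unit vector $\psi_0\in\cX$ put
\begin{equation}\label{delta}
\delta=\|Y_TO_T\cdots Y_1O_1\psi_0-Y_T\cdots Y_1\psi_0\| .
\end{equation}
The acceptance probabilities of the marked and the unmarked run differ by at most $\delta$.
So an algorithm that detects marks with error at most $1/3$ has $\delta\ge1/3$.

The steps of the algorithm are made available through the clock-controlled unitary
\[
\mathbf Y=\bigoplus_{n=1}^TY_n\quad\text{on }\mathbb C^T\otimes\cX .
\]

\subsection{The twisted walk on the time axis}

\begin{theorem}\label{reduction}
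There is a procedure, depending only on $T$, with the following properties.
It takes one copy of $\psi_0$ and makes $O(T)$ controlled calls to $\mathbf Y$, $\mathbf Y^{-1}$ and $I-2\Pi$.
All of its other operations act on $O(\log(T+1))$ ancilla qubits.
It leaves the register $\cX$ in $\ran\Pi$ with probability at least $\delta^2/10$.
\end{theorem}

\begin{proof}
Let $G$ be the path on $\{0,1,\dots,T\}$ with one half-loop added at each end.
Every vertex is the origin of two arcs, and we take $w\equiv1/\sqrt2$.
The arc with origin $n$ and terminus $n-1$ has the twist $Y_n$, its inverse has the twist $Y_n^{-1}$, and the half-loops have the twist $I$.
Every vertex carries the marking $\Pi$.
The arc label is stored in ancillas.
Then $C$ acts on the ancillas alone, and $S$ needs one controlled call to each of $\mathbf Y$ and $\mathbf Y^{-1}$.

For $f_0,\dots,f_T\in\cX$ write $\hat f=(T+1)^{-1/2}d_A^*f$. By the definition of $S$,
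\begin{equation}\label{energy}
\|\hat f\|^2=\frac1{T+1}\sum_{n=0}^T\|f_n\|^2,\qquad
\|\hat f-S\hat f\|^2=\frac1{T+1}\sum_{n=1}^T\|f_n-Y_nf_{n-1}\|^2 .
\end{equation}
Let $\psi_n=Y_n\cdots Y_1\psi_0$ be the unmarked run.
By \eqref{energy}, $\hat\psi$ is stationary.
To prepare it, put the arc label in the uniform superposition.
Then, for $n=1,\dots,T$, apply $Y_n$ if the origin of the arc is at least $n$.
This uses one copy of $\psi_0$ and $T$ calls to $\mathbf Y$.

We claim that
\begin{equation}\label{claim}
\delta^2\le8\,\capa_{2T+1}(\hat\psi).
\end{equation}
Let $h_0,\dots,h_T\in\cX$ satisfy $\Pi h_n=\Pi\psi_n$ for all $n$, and put
$a=\sum_{n=1}^T\|h_n-Y_nh_{n-1}\|$.
Lemma~\ref{hybrid} with $\phi_0=\psi_0$ and $\chi_n=\psi_n-h_n$ gives $\|\phi_T-\chi_T\|\le\|h_0\|+a$.
Hence
\[
\delta=\|\phi_T-\psi_T\|\le\|h_0\|+\|h_T\|+a .
\]
Since the $Y_n$ are unitary, $\|h_0\|+\|h_T\|\le2\|h_n\|+a$ for every $n$.
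Choose $n$ with $\|h_n\|\le\|\hat h\|$, and estimate $a$ by \eqref{energy} and the Cauchy--Schwarz inequality.
We obtain
\[
\delta\le2\|\hat h\|+2\sqrt{T(T+1)}\,\|\hat h-S\hat h\| .
\]
Squaring and minimizing over $h$ proves \eqref{claim}.

Now run the algorithm of Theorem~\ref{transport} on $\hat\psi$ with $\lambda=2T+1$ and $\varepsilon=1/5$.
It takes $O(T)$ steps and succeeds with probability at least $\frac45\cdot\frac18\,\delta^2=\delta^2/10$.
\end{proof}

\begin{remark}\rm
Suppose that each $Y_n$ consists of a controlled step of one fixed quantum walk, of any type, and operations on ancillas.
Then a call to $\mathbf Y$ costs one step of that walk.
It is also one step in the local model of Sect.~5.
For a circuit made of unrelated gates $Y_n$, a call to $\mathbf Y$ may cost much more than a single $Y_n$, and we make no claim about the total gate count in that case.
\end{remark}

\section{Search by the Szegedy walk}

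\subsection{Hitting time}

Let $G$ be connected, with conductances $c(e)=c(\bar e)>0$.
Put
\[
\mu(e)=\frac{c(e)}{\sum_{f\in D}c(f)},\qquad \pi(v)=\sum_{o(e)=v}\mu(e).
\]
The chain that traverses $e$ with probability $\mu(e)/\pi(o(e))$ is reversible, with stationary law $\pi$.
Every irreducible reversible chain on a finite set has this form.
We write $P$ for its transition operator and $(X_n)$ for the chain.
Its Szegedy walk has $\cX=\mathbb C$, trivial twist and weight $w(e)=\sqrt{\mu(e)/\pi(o(e))}$.
The vector $\psi_\pi=\sqrt\mu$ is stationary.

For a nonempty set $M\subset V$ define
\[
\tau_M=\min\{n\ge0:X_n\in M\},\qquad \HT=\mathbb E_\pi\tau_M,\qquad F_M(n)=\mathbb P_\pi(\tau_M<n).
\]
The hitting time is often defined by conditioning on $X_0\notin M$, which only increases it.
By stationarity and the union bound,
\begin{equation}\label{sub}
F_M(n')\le\lceil n'/n\rceil\,F_M(n)\qquad(n,n'\ge1).
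\end{equation}
The elements of $\cA$ are the vectors $e\mapsto\sqrt{\mu(e)}\,h(o(e))$ with $h:V\to\mathbb C$. So
\begin{equation}\label{capchain}
\capa_\lambda(\psi_\pi)=\min_{h=1\text{ on }M}\Big\{\|h\|_\pi^2+\frac{\lambda^2-1}4\,\cE(h)\Big\},
\end{equation}
where $\|\cdot\|_\pi$ is the norm of $L^2(\pi)$ and
\[
\cE(h)=\sum_{e\in D}\mu(e)\,|h(t(e))-h(o(e))|^2=2\langle h,(I-P)h\rangle_\pi .
\]

\begin{lemma}\label{laplace}
With $\rho=(\lambda^2-1)/(\lambda^2+1)$ and $0^0=1$, we have
\[
\capa_\lambda(\psi_\pi)=\mathbb E_\pi\,\rho^{\tau_M}.
\]
Consequently, for all integers $n,T\ge1$,
\begin{gather}
\capa_\lambda(\psi_\pi)\ge1-\frac{2\,\HT}{\lambda^2+1},\label{c1}\\
\capa_{\sqrt{2n-1}}(\psi_\pi)\ge e^{-1}F_M(n),\label{c2}\\
\capa_{2T+1}(\psi_\pi)\le6\,F_M(T^2).\label{c3}
\end{gather}
\end{lemma}

\begin{proof}
The quadratic form in \eqref{capchain} is $\langle h,Hh\rangle_\pi$, where
\[
H=I+\tfrac12(\lambda^2-1)(I-P)=\tfrac12(\lambda^2+1)(I-\rho P).
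\]
The function $h(v)=\mathbb E_v\rho^{\tau_M}$ equals $1$ on $M$ and satisfies $Hh=0$ off $M$.
As $H$ is positive definite, $h$ is the minimizer.
The functions $1-h$ and $Hh$ have disjoint supports, and $H1=1$. So
\[
\langle h,Hh\rangle_\pi=\langle1,Hh\rangle_\pi=\langle1,h\rangle_\pi=\mathbb E_\pi\rho^{\tau_M}.
\]

Inequality \eqref{c1} follows from $\rho^k\ge1-(1-\rho)k$.
In \eqref{c2} we have $\rho=1-1/n$, and $\rho^{n-1}\ge e^{-1}$.
For \eqref{c3}, let $\zeta\ge1$ be an integer random variable, independent of the chain, with $\mathbb P(\zeta>k)=\rho^k$.
Then $\mathbb E_\pi\rho^{\tau_M}=\mathbb E\,F_M(\zeta)$ and $\mathbb E\,\zeta=2T^2+2T+1\le5T^2$.
By \eqref{sub}, $\mathbb E\,F_M(\zeta)\le(1+\mathbb E\,\zeta/T^2)F_M(T^2)\le6F_M(T^2)$.
\end{proof}

\begin{theorem}\label{hitting}
Consider any irreducible reversible Markov chain on a finite set, and any nonempty marked set $M$.
\begin{enumerate}
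\item Given an upper bound $H_0\ge\HT$, a walk algorithm with $O(1+\sqrt{H_0})$ steps finds a marked vertex from one copy of $\psi_\pi$ with probability at least $3/4$.
\item Suppose that preparing $\psi_\pi$ costs $\mathsf S$ and that one step costs $\mathsf U$.
An algorithm that knows only $\mathsf S$ and $\mathsf U$ finds a marked vertex at expected cost
\[
O\big(\mathsf S+\mathsf U\,(1+\sqrt{\HT})\big).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
If $\lambda^2\ge16\,\HT$, then \eqref{c1} and Theorem~\ref{transport} with $\varepsilon=1/8$ give success probability at least $(7/8)^2>3/4$.
This proves (1).

For (2), run this algorithm with $\lambda=2^j\lambda_*$ for $j=0,1,2,\dots$ until it succeeds, where $\lambda_*=\max\{1,\mathsf S/\mathsf U\}$.
Attempt $j$ costs $O(2^j\lambda_*\mathsf U)$, including the preparation and the final test.
Once $\lambda^2\ge16\,\HT$, each attempt fails with probability at most $1/4$.
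The expected cost is therefore $O(\mathsf U\max\{\lambda_*,\sqrt{\HT}\})$.
\end{proof}

\begin{theorem}\label{law}
There is an absolute constant $\kappa>0$ with the following property.
For every irreducible reversible chain on a finite set, every nonempty $M$ and every $T\ge1$, the supremum $p_T$ of the success probabilities of walk algorithms with at most $T$ steps started in $\psi_\pi$ satisfies
\[
\kappa\,\mathbb P_\pi(\tau_M<T^2)\ \le\ p_T\ \le\ 12\,\mathbb P_\pi(\tau_M<T^2).
\]
The lower bound is attained by an algorithm that depends only on $T$.
\end{theorem}

\begin{proof}
The upper bound follows from Proposition~\ref{converse} and \eqref{c3}.

By Theorem~\ref{transport} and \eqref{c2}, there is an absolute constant $A\ge1$ such that $A\sqrt n$ steps give success probability at least $F_M(n)/(2e)$.
If $T\ge A$, take $n=\lfloor T^2/A^2\rfloor$. Then $F_M(T^2)\le\lceil2A^2\rceil F_M(n)$ by \eqref{sub}.
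If $T<A$, measure at once. This succeeds with probability $F_M(1)\ge F_M(T^2)/A^2$.
\end{proof}

\subsection{Effective resistance}

Let $\sigma$ be a probability distribution on $V$, and put $W=\frac12\sum_{e\in D}c(e)$.
A \emph{flow} from $\sigma$ to $M$ is a real function $\theta$ on $D$ with $\theta(\bar e)=-\theta(e)$ and
$\sum_{o(e)=v}\theta(e)=\sigma(v)$ for all $v\notin M$.
The effective resistance $R(\sigma,M)$ is the least value of $\frac12\sum_{e\in D}\theta(e)^2/c(e)$ over such flows.

Fix $R>0$. Following Belovs \cite{Bel}, add at each $v$ with $\sigma(v)>0$ a half-loop $\ell_v$ with conductance $\sigma(v)/R$ and twist $-1$.
We use the twisted Szegedy walk of the enlarged network, with $w(e)$ proportional to $\sqrt{c(e)}$ at each vertex.
The initial state is $\psi_\sigma=\sum_v\sqrt{\sigma(v)}\,\delta_{\ell_v}$.

\begin{theorem}\label{resistance}
There is an algorithm that uses $O(1)$ copies of $\psi_\sigma$ and $O(1+\sqrt{WR})$ steps of this walk, and finds a marked vertex with probability at least $2/3$ for every nonempty $M$ with $R(\sigma,M)\le R$.
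An upper bound on $W$ may be used in place of $W$.
\end{theorem}

\begin{proof}
We first repeat Belovs' detection argument in our notation.
Let $y(e)=\sqrt{c(e)}$ on all old and new arcs.
Then $y\in\cA$, $\|y\|^2=2W+1/R$ and $y-Uy=y-Sy=2R^{-1/2}\psi_\sigma$.
By telescoping,
\[
\Big\|\frac1T\sum_{n=0}^{T-1}U^n\psi_\sigma\Big\|\le\frac{\sqrt{2WR+1}}{T}\le\frac14
\qquad\text{for }T=\lceil4\sqrt{2WR+1}\,\rceil .
\]
Let $\theta$ be the flow of least energy, and put
\[
\phi=\sqrt R\,\psi_\sigma-\sum_{e\in D}\frac{\theta(e)}{\sqrt{c(e)}}\,\delta_e ,
\]
where the sum runs over the old arcs.
The flow condition says that $\phi\perp\cA_0$, and we have $S\phi=-\phi$.
So $U_M\phi=\phi$.
Since $\|\phi\|^2\le3R$ and $\langle\phi,\psi_\sigma\rangle=\sqrt R$,
\[
\Big\|\frac1T\sum_{n=0}^{T-1}U_M^n\psi_\sigma\Big\|\ge\frac1{\sqrt3}.
\]

Now put a counter in the uniform superposition of $0,\dots,T-1$.
Let $Y_n$ apply $U$, and let $O_n$ apply $CC_M$, if the counter is at least $n$.
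Each $O_n$ is the identity on $\ker\Pi$, and $U\,CC_M=U_M$.
Projecting the counter onto the uniform superposition shows that the quantity \eqref{delta} satisfies $\delta\ge3^{-1/2}-1/4>0.3$.
A call to $\mathbf Y^{\pm1}$ costs two steps.
By Theorem~\ref{reduction}, $O(T)$ steps find a marked vertex with probability at least $0.009$.
Repeat this a constant number of times.
\end{proof}

For example, take a rooted tree with at most $N$ vertices and depth at most $\ell$, with unit conductances and $\sigma$ concentrated at the root.
Then $W\le N$ and $R(\sigma,M)\le\ell$, so a marked vertex is found in $O(\sqrt{N\ell})$ steps.
This is the cost of detection in Montanaro's backtracking algorithm \cite{Mon}.
The finding algorithms of \cite{Mon,JW,Pid} carry additional factors.

\section{Grover walk on crystal lattices}

\subsection{Local algorithms}

We use the model of \cite{AA} with the locality condition called Z-locality there, and we allow general oracle calls.

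\begin{definition}
A \emph{local algorithm} with $T$ steps on a graph $G$ acts on $\ell^2(V)\otimes\cX$, where the finite-dimensional memory $\cX$ is arbitrary.
It applies $Y_TO_T\cdots Y_1O_1$ to an initial state that does not depend on $M$.
The unitary $Y_n$ does not depend on $M$, and has no matrix elements between distinct non-adjacent vertices.
The unitary $O_n$ acts on $\delta_v\otimes\cX$ as a prescribed unitary if $v\in M$, and as the identity otherwise.
The algorithm \emph{succeeds} if the final position lies in $M$.
\end{definition}

Measurements and classical control can be deferred by enlarging the memory.
In particular, every walk algorithm is a local algorithm with the same number of steps.

\begin{corollary}
Let $G$ be any finite graph, and let $\mathcal F$ be any family of nonempty vertex sets.
Suppose that a local algorithm with $T$ steps, started at a vertex $s$, distinguishes every $M\in\mathcal F$ from the empty set with error at most $1/3$.
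Then a local algorithm with $O(T)$ steps, started at $s$, finds a vertex of $M$ with probability at least $2/3$ for every $M\in\mathcal F$.
\end{corollary}

\begin{proof}
Store the ancillas of Theorem~\ref{reduction} in the memory.
Direct sums and inverses of the $Y_n$ are local, so that theorem gives a local algorithm with success probability at least $1/90$.
After a failure the walker is within distance $O(T)$ of $s$.
It can walk back and repeat the attempt with fresh memory.
\end{proof}

\subsection{Optimality of the Grover walk}

Let $G$ be a crystal lattice: a connected graph on which $\mathbb Z^d$ acts freely, with a finite quotient $G^{(o)}=(V^{(o)},D^{(o)})$.
For $L\ge1$ let $G_L=(V_L,D_L)$ be the quotient of $G$ by $L\mathbb Z^d$.
The group $\Gamma_L=(\mathbb Z/L\mathbb Z)^d$ acts freely on $G_L$, and $|D_L|=L^d|D^{(o)}|$.
We take unit conductances, so that the chain is the simple random walk and its Szegedy walk is the Grover walk.

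Fix a nonempty set $M\subset V_L$.
The marked set is the translate $M+x$, where $x\in\Gamma_L$ is uniformly random and unknown.
Let $p_T^{\mathrm{loc}}(M)$ be the supremum of the average success probability over all local algorithms with at most $T$ steps.
These algorithms may know $M$, start in any state, and use coins that depend on time and position.

\begin{theorem}\label{crystal}
For every crystal lattice, all $L,T\ge1$ and every nonempty $M\subset V_L$,
\[
\kappa\,\mathbb P_\pi(\tau_M<T^2)\ \le\ p_T^{\mathrm{loc}}(M)\ \le\ 12\,|D^{(o)}|\;\mathbb P_\pi(\tau_M<T^2),
\]
where $\kappa$ is the constant of Theorem~\ref{law}.
The lower bound is attained for every $x$ by an algorithm that is built from the Grover walk and does not depend on $M$.
\end{theorem}

\begin{proof}
The lower bound is Theorem~\ref{law}, since $F_{M+x}=F_M$.

For the upper bound, take a local algorithm and let $\psi_n=Y_n\cdots Y_1\psi_0$ be its unmarked run.
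This run does not depend on $x$.
Let $h$ be the minimizer in \eqref{capchain} for $\lambda=2T+1$.
Put $h_x(v)=h(v-x)$, and regard $h_x$ as a multiplication operator.
The vectors $\chi_n=(1-h_x)\psi_n$ vanish on $M+x$.
By Lemma~\ref{hybrid} and the Cauchy--Schwarz inequality, the success probability for the translate $x$ is at most
\begin{equation}\label{bound}
2\|h_x\psi_0\|^2+2T\sum_{n=1}^T\|(Y_nh_x-h_xY_n)\psi_{n-1}\|^2 .
\end{equation}

Fix a vertex $u$.
By locality, the component at $u$ of $(Y_nh_x-h_xY_n)\psi$ equals the component at $u$ of $Y_n$ applied to
\[
\sum_{v\sim u}\big(h_x(v)-h_x(u)\big)\,\delta_v\otimes\psi(v),
\]
where $v$ runs over the neighbours of $u$.
Taking squared norms and summing over $u$, we get
\[
\|(Y_nh_x-h_xY_n)\psi\|^2\le\sum_{v\in V_L}\|\psi(v)\|^2\sum_{o(e)=v}|h_x(t(e))-h_x(o(e))|^2 .
\]
The action of $\Gamma_L$ is free, $\mu(e)=1/|D_L|$ and $\pi(v)\ge1/|D_L|$.
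So for every $v$,
\begin{align*}
L^{-d}\sum_{x\in\Gamma_L}|h_x(v)|^2&\le|D^{(o)}|\,\|h\|_\pi^2,\\
L^{-d}\sum_{x\in\Gamma_L}\ \sum_{o(e)=v}|h_x(t(e))-h_x(o(e))|^2&\le|D^{(o)}|\,\cE(h).
\end{align*}
Each $\psi_n$ is a unit vector independent of $x$.
Hence the average of \eqref{bound} over $x$ is at most
\[
2|D^{(o)}|\big(\|h\|_\pi^2+T^2\cE(h)\big)\le2|D^{(o)}|\,\capa_{2T+1}(\psi_\pi).
\]
Inequality \eqref{c3} completes the proof.
\end{proof}

For the three examples of \cite{HKSS}, the constant $|D^{(o)}|$ equals $2d$ on $\mathbb Z^d$ and $6$ on the triangular and hexagonal lattices.
On each of them, and for every shape of the marked set, no local quantum algorithm improves on the Grover walk by more than a constant factor in success probability.

\end{document}
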